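# Uniqueness and nondegeneracy of ground states for the Ostrovsky, Benjamin and Kawahara equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state of the Ostrovsky equation is unique up to symmetries and nondegenerate, for every speed $\omega<2$ and every integer power $p\ge2$. This is a case of a general theorem for $F(-\partial_x^2)u=u^p$ with $F$ operator convex. The theorem also covers the Benjamin, Kawahara and one-dimensional biharmonic Schrödinger equations whenever their symbols are positive, and $(-\partial_x^2)^\sigma u+u=u^p$ for $1\le\sigma\le2$. The ground states may change sign, and the proof is not perturbative. For $p=2,3$ we deduce that every energy minimizer of prescribed mass is orbitally stable, and that it is unique up to symmetries outside a locally finite set of masses. We also show that the primary homoclinic orbit of $u''''+\omega u''+u=u^2$ is transverse for all $\omega<2$.

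## 1. Introduction

The Ostrovsky equation
$$(u_t-u_{xxx}-(u^p)_x)_x=u \tag{1.1}$$
models long waves in a rotating fluid ($p=2$) and short optical pulses ($p=3$). A solitary wave $u=\phi(x-\omega t)$ satisfies
$$m(D)\phi=\phi^p, \tag{1.2}$$
where $m(D)$ is the Fourier multiplier with symbol $m(\xi)=\xi^2+\xi^{-2}-\omega$. This symbol is positive exactly when $\omega<2$. A *ground state* is a nonzero solution of least action.

The stability theory of these waves depends on two questions. Is the ground state unique? Is it *nondegenerate*, meaning that the kernel of
$$L=m(D)-p\phi^{p-1}$$
is spanned by $\phi'$? The usual methods need a maximum principle or an oscillation theorem. Ostrovsky waves change sign, and their tails oscillate when $|\omega|<2$. The same obstacle arises for other equations with competing dispersive terms.

### Previous results

**Ostrovsky equation.** Liu and Varlamov [LV] and Levandosky and Liu [LL] constructed ground states and proved stability results for *sets* of minimizers. Liu [Li] and Liu and Ohta [LO] proved orbital stability for $p=2$ and large negative speeds. Zhang and Liu [ZL] proved uniqueness for $p=2$ in a range of negative speeds, by a sliding method.

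Posukhovskyi and Stefanov [PS] constructed energy minimizers of every mass, for a range of powers that includes $p=2,3$. They proved the weak nondegeneracy $\phi\perp\ker L$, and spectral stability under the assumption $\langle L^{-1}\phi,\phi\rangle\ne0$. They left uniqueness and nondegeneracy open. Han and Gao [HG] extended their results to mixed nonlinearities.

**Benjamin equation.** Uniqueness and stability of individual waves are known near the KdV limit [ABR, ADM]. Angulo [An] proved stability of the set of minimizers.

**Fourth-order equations.** For $u''''+\omega u''+u=u^2$ with $\omega\le-2$, the homoclinic orbit is unique and transverse, by work of Amick and Toland [AT] and of Buffoni, Champneys and Toland [BCT]. Transversality persists for $\omega$ slightly above $-2$. In [BCT] the branch was followed numerically up to $\omega=2$. See [KM] for perturbative results on the generalized Kawahara equation.

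**General symbols.** Frank and Lenzmann [FL] proved uniqueness and nondegeneracy for $m=|\xi|^{2\sigma}+1$ with $0<\sigma<1$, where ground states are positive. Albert [Al] proved nondegeneracy when $\hat\phi>0$ and $\widehat{\phi^{p-1}}$ is a Pólya frequency function of order two. This fails for the quadratic Ostrovsky equation, where $\hat\phi(0)=0$. For odd $p$ and a large class of symbols, Lenzmann and Sok [LS] and Bugiera, Lenzmann and Sok [BLS] showed that ground states satisfy $\hat\phi\ge0$ up to symmetries.

### Results

Throughout, $p\ge2$ is an integer. We write $u(x)=\int\hat u(\xi)e^{ix\xi}d\xi$, so that $\widehat{uv}=\hat u*\hat v$.

**Definition.** A symbol $m(\xi)=F(\xi^2)$ is *admissible* if $\inf_{t>0}F(t)>0$, $F(t)\to\infty$ as $t\to\infty$, and
$$F(t)=a_0+a_1t+a_2t^2+\int_{[0,\infty)}\frac{(t-1)^2}{t+r}\,d\nu(r). \tag{1.3}$$
Here $a_0,a_1\in\mathbb R$, $a_2\ge0$, and $\nu$ is a nonnegative measure with $\int(1+r)^{-1}d\nu<\infty$.

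Formula (1.3) describes exactly the operator convex functions on $(0,\infty)$ (see [FHR]), but we use only the formula. The following symbols are admissible.

| Equation | Symbol | Range |
|---|---|---|
| Ostrovsky | $\xi^2+\xi^{-2}-\omega$ | $\omega<2$ |
| Kawahara, biharmonic NLS | $\xi^4-\omega\xi^2+1$ | $\omega<2$ |
| Benjamin | $\xi^2-2\gamma\lvert\xi\rvert+1$ | $0\le\gamma<1$ |
| Fractional KdV and NLS | $\lvert\xi\rvert^{2\sigma}+1$ | $1\le\sigma\le2$ |

In the first row $F(t)=2-\omega+(t-1)^2/t$. The last two rows follow from the classical formula
$$t^\sigma=1+\sigma(t-1)-\frac{\sin\pi\sigma}{\pi}\int_0^\infty\frac{(t-1)^2}{t+r}\,\frac{r^\sigma\,dr}{(1+r)^2},\qquad 0<\sigma<2 .$$

Let $X$ be the Hilbert space of real functions with
$$\|u\|^2=(u,u)=2\pi\int m|\hat u|^2d\xi<\infty .$$
Put $N(u)=\int u^{p+1}dx$. The action is $\frac12\|u\|^2-\frac1{p+1}N(u)$.

**Theorem 1.** *Let $m$ be admissible.*

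**(a)** *Equation (1.2) has exactly one nonzero solution $\phi\in X$ with $\hat\phi\ge0$. It is smooth and even, and $\hat\phi>0$ almost everywhere.*

**(b)** *The ground states are exactly the translates of $\phi$ if $p$ is even, and of $\pm\phi$ if $p$ is odd. Their positive multiples are exactly the nonzero optimizers of the inequality*
$$N(u)\le\|\phi\|^{1-p}\|u\|^{p+1},\qquad u\in X. \tag{1.4}$$

**(c)** *The operator $L$ has Morse index one, and $\ker L=\mathbb R\phi'$.*

**(d)** *If $m_\tau=m_*+\tau q$ is admissible for all $\tau$ in an open interval, then $\tau\mapsto\phi_\tau\in X$ is real analytic.*

To state the dynamical consequences, let $m_0=m-\inf m$ and consider
$$u_t=\partial_x\big(u^p-m_0(D)u\big). \tag{1.5}$$
Its energy and mass are
$$E(u)=\pi\int m_0|\hat u|^2d\xi-\frac{N(u)}{p+1},\qquad M(u)=\frac12\int u^2dx .$$
For $s>0$, let $\phi_s$ be the solution in Theorem 1(a) for the symbol $m_0+s$. Then $\phi_s(x+st)$ solves (1.5). Put
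$$d(s)=E(\phi_s)+sM(\phi_s).$$
For $m_0=(\xi-1/\xi)^2$, equation (1.5) is (1.1) in a moving frame, and $s=2-\omega$.

We call $\phi_s$ *orbitally stable* if for every $\varepsilon>0$ there is $\delta>0$ with the following property. Whenever $u\in C([0,T);X)$ conserves $E$ and $M$, and $\|u(0)-\phi_s\|<\delta$, we have
$$\inf_y\|u(t)-\phi_s(\cdot-y)\|<\varepsilon\quad\text{for all }t<T.$$
For (1.1) with $p=2$, every datum in $X$ generates a global solution that conserves $E$ and $M$ [LM].

**Theorem 2.** *Let $m$ be admissible.*

**(a)** *The function $d$ is real analytic, with $d'(s)=M(\phi_s)$ and $d''(s)=-\langle L^{-1}\phi_s,\phi_s\rangle_{L^2}$. If $s$ is a strict local minimum of $r\mapsto d(r)-rd'(s)$, in particular if $d''(s)>0$, then $\phi_s$ is orbitally stable.*

*Now let $p\in\{2,3\}$.*

**(b)** *For every $\lambda>0$, the set $Z_\lambda$ of minimizers of $d(s)-\lambda s$ on $(0,\infty)$ is finite and nonempty. The minimizers of $E$ on $\{M=\lambda\}$ are exactly the ground states with $s\in Z_\lambda$. Each of them is orbitally stable.*

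**(c)** *For all $\lambda$ outside a locally finite subset of $(0,\infty)$, the set $Z_\lambda$ is a single point $s$, and $\langle L^{-1}\phi_s,\phi_s\rangle_{L^2}<0$.*

For the two physical models, this upgrades the conditional spectral stability in [PS] to orbital stability of each minimizer, with no assumption on $\langle L^{-1}\phi,\phi\rangle$.

**Theorem 3.** *For every $\omega<2$, the ground state gives a homoclinic orbit, transverse in the zero energy level, of each of the Hamiltonian equations*
$$u''''+\omega u''+u=u^p,\qquad z''''+\omega z''+z+((z')^p)'=0. \tag{1.6}$$
*In particular, the Amick–Toland solution of $u''''+\omega u''+u=u^2$ continues to an analytic branch of transverse homoclinic orbits over all of $\omega<2$. Its amplitude tends to zero as $\omega\uparrow2$.*

This proves the numerical observation of [BCT] for the primary branch.

**What is not proved.** The method needs a polynomial power $u^p$, so it does not cover the other nonlinearities in [PS]. We also do not prove that $d''>0$ everywhere. By Theorem 2(b), the question in [PS] of whether every speed comes from a mass-constrained minimizer is, for $p=2,3$, equivalent to the convexity of $d$. We leave that question open.

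### Method

Call a nonzero solution with $\hat\phi\ge0$ a *positive definite solution*. We study all such solutions, without assuming that they minimize anything.

1. On odd functions, the quadratic form of $L$ is the integral of a square in Fourier variables.
2. An even function vanishing at $0$ can be reflected to an odd one without increasing this form. This is where (1.3) is used, and it determines the even sector.
3. The Palais–Smale condition holds in the cone $\{\hat u\ge0\}$.
4. A gradient flow preserves the cone, and by steps 1 and 2 all its equilibria there are attracting. Connectedness leaves room for only one.

The replacement of $\hat u$ by $|\hat u|$ and the analysis of its equality case come from [LS, BLS]. Step 2 is a reflection positivity argument, related to the identities in [LoM]. The flow is a continuous analogue of Petviashvili's iteration. Section 6 uses Shatah's convexity argument [Sh], as in [LL], and the duality between action and energy minimizers, as in [DST].

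## 2. Preliminaries

By (1.3), $F$ is smooth and convex. Since $\inf F>0$ and $F\to\infty$, it follows that $m\ge c(1+\xi^2)$. Hence $X\subset H^1$ and
$$\|u\|_{L^\infty}\le\|\hat u\|_{L^1}\le C\|u\|.$$
If $u_k\rightharpoonup u$ in $X$, then $u_k\to u$ locally uniformly, $u_k^j\rightharpoonup u^j$ in $L^2$ for each integer $j\geq1$, and
$$\int g\,\hat u_k\to\int g\,\hat u\qquad\text{for every }g\in L^\infty(\mathbb R;\mathbb C). \tag{2.1}$$

The operator $R=m(D)^{-1}$ is bounded from $L^2$ to $X$ and from $H^k$ to $H^{k+2}$. It satisfies $(Rf,v)=\int fv$. Equation (1.2) means $\phi=R(\phi^p)$. Every solution therefore lies in all the spaces $H^k$, and satisfies
$$\|\phi\|^2=N(\phi),\qquad \phi'=pR(\phi^{p-1}\phi')\in X .$$

Let $X_e$ and $X_o$ be the even and odd subspaces of $X$. The set $\mathcal C=\{u\in X:\hat u\ge0\}$ is a closed convex cone in $X_e$.

Put $n=p+1$ and $\Gamma=\{\xi\in\mathbb R^n:\xi_1+\dots+\xi_n=0\}$. Give $\Gamma$ the measure $2\pi\,d\xi_1\cdots d\xi_p$, which is invariant under permutations of all $n$ coordinates. For $u_1,\dots,u_n\in X$,
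$$\int u_1\cdots u_n\,dx=\int_\Gamma\hat u_1(\xi_1)\cdots\hat u_n(\xi_n). \tag{2.2}$$
A positive definite solution satisfies $m\hat\phi=\hat\phi^{*p}$, the $p$-fold convolution. So for every even measurable $f\ge0$,
$$2\pi\int mf\hat\phi\,d\xi=\int_\Gamma f(\xi_1)\hat\phi(\xi_2)\cdots\hat\phi(\xi_n). \tag{2.3}$$

**Lemma 4.** *If $\phi$ is a positive definite solution, then $\hat\phi$ is continuous and strictly positive on $\mathbb R\setminus\{0\}$. In particular $\phi(0)>0$ and $\phi''(0)<0$.*

*Proof.* Since $\hat\phi\in L^1\cap L^2$, the function $g=\hat\phi^{*p}$ is continuous, and $\hat\phi=g/m$. The set $U=\{g>0\}$ is open, symmetric and nonempty. By the convolution formula, any sum of $p$ points of $U$ lies in $U$. By induction, so does any sum of $k=1+j(p-1)$ points, for every $j\ge1$.

Choose $(b-\delta,b+\delta)\subset U$. Adding $k$ copies of this interval with alternating signs gives an interval of radius $k\delta$ centred at $0$ or $b$. Letting $j\to\infty$ gives $U=\mathbb R$. Finally, $\phi(0)=\int\hat\phi$ and $\phi''(0)=-\int\xi^2\hat\phi$. ∎

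## 3. The linearization at a positive definite solution

In this section $\phi$ is any positive definite solution. Define
$$Kw=R(\phi^{p-1}w),\qquad Q(w)=\|w\|^2-p\int\phi^{p-1}w^2=((I-pK)w,w).$$
Thus $Q$ is the quadratic form of $L$, and $\ker L=\ker(I-pK)$.

The operator $K$ is self-adjoint on $X$, preserves parity, and satisfies $K\phi=\phi$. It is compact, because $w_k\rightharpoonup0$ implies $\phi^{p-1}w_k\to0$ in $L^2$ by dominated convergence.

**Lemma 5 (odd functions).** *For $w\in X_o$ we have $Q(w)\ge0$, with equality exactly when $w\in\mathbb R\phi'$.*

*Proof.* By Lemma 4 we can write $\hat w=i\theta\hat\phi$, with $\theta$ real, odd and locally integrable on $\mathbb R\setminus\{0\}$. Let $\mu$ be the measure on $\Gamma$ with density $\hat\phi(\xi_1)\cdots\hat\phi(\xi_n)$. By (2.3) and (2.2),
$$\|w\|^2=\int\theta(\xi_1)^2d\mu,\qquad \int\phi^{p-1}w^2dx=-\int\theta(\xi_1)\theta(\xi_2)\,d\mu .$$
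Since $\mu$ is invariant under permutations and $p=n-1$,
$$Q(w)=\frac1n\int\big(\theta(\xi_1)+\dots+\theta(\xi_n)\big)^2d\mu\ \ge0. \tag{3.1}$$

Suppose $Q(w)=0$. The density of $\mu$ is positive almost everywhere, so
$$\theta(\xi_1)+\dots+\theta(\xi_p)=\theta(\xi_1+\dots+\xi_p)\quad\text{a.e. in }\mathbb R^p. \tag{3.2}$$
By Fubini's theorem we can fix $\xi_2,\dots,\xi_p$, with sum $b\ne0$, so that (3.2) holds for almost every $\xi_1$. Then $\theta(\xi)-\theta(\xi+b)$ is constant almost everywhere, so $\theta$ is integrable near $0$ as well.

We may now apply $\partial_{\xi_1}\partial_{\xi_2}$ to (3.2) in the sense of distributions. This gives $\theta''=0$. Since $\theta$ is odd, $\theta(\xi)=\alpha\xi$, that is, $w=\alpha\phi'$. Conversely, (3.1) vanishes for such $\theta$. ∎

**Lemma 6 (reflection).** *Let $w\in X_e\cap H^2$ with $w(0)=0$, and put $w^\flat(x)=\operatorname{sgn}(x)w(x)$. Then $w^\flat\in X_o$ and $Q(w^\flat)\le Q(w)$.*

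*Proof.* The function $w$ is even and $C^1$, so $w'(0)=0$. Thus $w^\flat\in H^2$, and its derivatives of orders $0,1,2$ have the same $L^2$ norms as those of $w$.

For any real $u\in H^2$, formula (1.3) and Tonelli's theorem give
$$2\pi\int m|\hat u|^2=a_0\|u\|_{L^2}^2+a_1\|u'\|_{L^2}^2+a_2\|u''\|_{L^2}^2+\int B_r(u)\,d\nu(r), \tag{3.3}$$
where both sides may be infinite and
$$B_r(u)=2\pi\int\frac{(\xi^2-1)^2}{\xi^2+r}|\hat u|^2d\xi .$$
For $r>0$, the identity $\frac{(t-1)^2}{t+r}=t-(2+r)+\frac{(1+r)^2}{t+r}$ yields
$$B_r(u)=\|u'\|_{L^2}^2-(2+r)\|u\|_{L^2}^2+\frac{(1+r)^2}{2\sqrt r}\iint e^{-\sqrt r|x-y|}u(x)u(y)\,dx\,dy .$$
Replacing $w$ by $w^\flat$ only changes the sign of the last integrand on the two quadrants where $xy<0$. There $|x-y|=|x|+|y|$, so
$$B_r(w)-B_r(w^\flat)=\frac{2(1+r)^2}{\sqrt r}\Big(\int_0^\infty e^{-\sqrt r\,x}w(x)\,dx\Big)^2\ge0 .$$
Monotone convergence as $r\downarrow0$ gives $B_0(w^\flat)\le B_0(w)$ too. By (3.3), $w^\flat\in X$ and $\|w^\flat\|\le\|w\|$. Since $(w^\flat)^2=w^2$, the lemma follows. ∎

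**Proposition 7.** *Let $Y=\{w\in X_e:(w,\phi)=0\}$. There is $c>0$ such that $Q(w)\ge c\|w\|^2$ on $Y$. Moreover, $L$ has Morse index one, $\ker L=\mathbb R\phi'$, and $I-pK$ is invertible on $X_e$.*

*Proof.* The compact self-adjoint operator $K$ preserves $Y$. If the first assertion fails, there is therefore $w\in Y\setminus\{0\}$ with $Kw=\kappa w$ and $\kappa\ge1/p$. Then $Q(w)\le0$, and $w=\kappa^{-1}R(\phi^{p-1}w)\in H^2$.

Put $\beta=w(0)/\phi(0)$ and $v=w-\beta\phi$, so that $v(0)=0$. We have $(I-pK)\phi=-(p-1)\phi$ and $(w,\phi)=0$. Lemmas 5 and 6 now give
$$0\le Q(v^\flat)\le Q(v)=Q(w)-(p-1)\beta^2\|\phi\|^2\le0 .$$
Hence $\beta=0$ and $Q(w^\flat)=0$. By Lemma 5, $w=\alpha\phi'$ on $(0,\infty)$ for some $\alpha$. Since $w$ is even and $C^1$,
$$0=w'(0)=\alpha\phi''(0).$$
Lemma 4 gives $\alpha=0$, so $w=0$, a contradiction.

The other assertions follow from Lemma 5 and the $K$-invariant orthogonal decomposition $X=\mathbb R\phi\oplus Y\oplus X_o$. ∎

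## 4. Compactness in the cone

**Lemma 8.** *Let $\phi$ be a positive definite solution, and let $v\in X$ be a nonzero solution with $|\hat v|\le\hat\phi$. Then $|\hat v|=\hat\phi$ almost everywhere.*

*Proof.* The function $h=|\hat v|$ is even and satisfies $mh\le h^{*p}$. Using $h\le\hat\phi$ and (2.3),
$$\begin{aligned}
2\pi\int mh\hat\phi&\le\int_\Gamma h(\xi_1)\cdots h(\xi_p)\hat\phi(\xi_n)\\
&\le\int_\Gamma h(\xi_1)h(\xi_2)\hat\phi(\xi_3)\cdots\hat\phi(\xi_n)\\
&\le\int_\Gamma h(\xi_1)\hat\phi(\xi_2)\hat\phi(\xi_3)\cdots\hat\phi(\xi_n)=2\pi\int mh\hat\phi .
\end{aligned}$$
These integrals are finite, so equality holds throughout. By Lemma 4, the last equality forces $h(\xi_1)(\hat\phi-h)(\xi_2)=0$ for almost every $(\xi_1,\xi_2)\in\mathbb R^2$. Since $h\ne0$, we get $h=\hat\phi$. ∎

**Proposition 9.** *Let $(u_k)\subset\mathcal C$ be bounded, with $u_k-R(u_k^p)\to0$ in $X$. Then a subsequence converges strongly in $X$ to a solution of (1.2) in $\mathcal C$.*

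*Proof.* Pass to a subsequence with $u_k\rightharpoonup\phi\in\mathcal C$. By Section 2, every weak limit of translates of $u_k$ solves (1.2). In particular $\phi$ does.

It suffices to prove that $u_k\to\phi$ uniformly. Indeed, interpolation with the $L^2$ bound then gives convergence in $L^{2p}$. Hence $R(u_k^p)\to R(\phi^p)$, and so $u_k\to\phi$, in $X$.

Suppose the convergence is not uniform. Along a subsequence there are then points $x_k$ with $|x_k|\to\infty$ such that $u_k(\cdot+x_k)\rightharpoonup v$, where $v$ is a nonzero solution. For every bounded $g$, (2.1) gives
$$\Big|\int g\hat v\Big|=\lim\Big|\int g\,e^{ix_k\xi}\hat u_k\Big|\le\lim\int|g|\hat u_k=\int|g|\hat\phi .$$
Thus $|\hat v|\le\hat\phi$, and in particular $\phi\ne0$. By Lemma 8, $\hat v=\chi\hat\phi$ for a measurable $\chi$ with $|\chi|=1$.

We show that this second profile forces infinitely many others. By (2.1) again,
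$$\int|e^{ix_k\xi}-\chi|^2\hat u_k=2\int\hat u_k-2\operatorname{Re}\int\bar\chi\,e^{ix_k\xi}\hat u_k\longrightarrow2\int\hat\phi-2\operatorname{Re}\int\bar\chi\hat v=0 .$$
For each integer $j\ge1$ we have $|e^{ijx_k\xi}-\chi^j|\le j|e^{ix_k\xi}-\chi|$. The Cauchy–Schwarz inequality for the measure $\hat u_k\,d\xi$ then shows that, for every $x$,
$$u_k(x+jx_k)=\int e^{ix\xi}\chi^j\hat u_k\,d\xi+o(1)\longrightarrow v_j(x):=\int e^{ix\xi}\chi^j\hat\phi\,d\xi .$$
By Plancherel's theorem, $\|v_j\|_{L^2}=\|\phi\|_{L^2}$.

For fixed $J$ and $A$, the intervals $[jx_k-A,jx_k+A]$ with $1\le j\le J$ are disjoint when $k$ is large. Apply Fatou's lemma on each of them, and then let $A\to\infty$. This gives
$$\liminf\|u_k\|_{L^2}^2\ge J\|\phi\|_{L^2}^2 .$$
Since $J$ is arbitrary, this contradicts the boundedness of $(u_k)$. ∎

## 5. Proof of Theorem 1

Let $\Sigma=\{u\in\mathcal C:\|u\|=1\}$. This set is nonempty. It is path connected, because the segment between two of its points lies in $\mathcal C\setminus\{0\}$ and can be normalized. Consider the differential equation in $X_e$
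$$\dot u=V(u):=R(u^p)-N(u)u . \tag{5.1}$$
The map $V$ is a continuous polynomial, so it is Lipschitz on bounded sets.

**Step 1: the flow preserves $\Sigma$.** We have $\frac{d}{dt}\|u\|^2=2N(u)(1-\|u\|^2)$. Solutions starting on the unit sphere therefore stay on it, and exist for all time.

Choose $A$ with $|N(u)|\le A$ whenever $\|u\|\le2$, and write (5.1) as
$$u(t)=e^{-At}u(0)+\int_0^te^{-A(t-t')}\big[R(u^p)+(A-N(u))u\big](t')\,dt' .$$
The bracket lies in $\mathcal C$ if $u\in\mathcal C$ and $\|u\|\le2$. So for $u(0)\in\Sigma$, the Picard iterates stay in $\mathcal C$ on a time interval of fixed length. Repeating this argument gives $u(t)\in\Sigma$ for all $t\ge0$.

**Step 2: each orbit accumulates at a normalized positive definite solution.** Since $(u,\dot u)=0$,
$$\frac d{dt}N(u)=n\,(R(u^p),\dot u)=n\|\dot u\|^2. \tag{5.2}$$
On $\Sigma$ the functional $N$ is bounded, and it is nonnegative by (2.2). So $N(u(t))$ increases to a limit $\ell\ge0$. If $\ell=0$, then $N(u)\equiv0$ and $\dot u\equiv0$. This gives $R(u^p)=0$, which is impossible. Hence $\ell>0$.

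By (5.2) there are times $t_k\to\infty$ with $\dot u(t_k)\to0$. The functions $\ell^{-1/(p-1)}u(t_k)$ satisfy the hypotheses of Proposition 9 and have constant nonzero norm. Along a subsequence, therefore, $u(t_k)\to\phi/\|\phi\|$ for some positive definite solution $\phi$. In particular such a solution exists.

**Step 3: each of these equilibria is attracting.** Let $\phi$ be any positive definite solution, and put $e=\phi/\|\phi\|$. Then $N(e)=\|\phi\|^{1-p}$ and $V(e)=0$. Differentiating $V$ gives
$$V'(e)w=N(e)\big[(pK-I)w-(p+1)(w,e)e\big].$$
This operator is self-adjoint on $X_e$. It equals $-2N(e)$ on $\mathbb Re$ and $-N(e)(I-pK)$ on $Y$. By Proposition 7 it is bounded above by a negative constant. Hence, for some $c>0$,
$$\frac d{dt}\|u-e\|^2\le-c\|u-e\|^2$$
in a small ball around $e$ in $X_e$. Every orbit that enters this ball converges to $e$.

**Step 4: uniqueness.** By Steps 2 and 3, every orbit in $\Sigma$ converges to one of these equilibria. Their basins of attraction in $\Sigma$ are disjoint and nonempty. They are open, by Step 3 and continuous dependence on the initial value. Since $\Sigma$ is connected, there is only one equilibrium $e$. It determines $\phi$ through $\|\phi\|^{1-p}=N(e)$. With Lemma 4 and Proposition 7, this proves (a) and (c).

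**Step 5: ground states.** By (5.2), $N(u)\le N(e)$ for all $u\in\Sigma$. Equality forces the orbit of $u$ to be stationary, so that $u=e$.

Now let $u\in X$ be any unit vector, and define $u^\sharp\in\Sigma$ by $\widehat{u^\sharp}=|\hat u|$. By (2.2),
$$N(u)\le N(u^\sharp)\le N(e).$$
This proves (1.4).

Suppose equality holds. Then $u^\sharp=e$, so $\hat u=\chi\hat e$ with $|\chi|=1$ and $\chi(-\xi)=\overline{\chi(\xi)}$. By (2.2) and Lemma 4, $\chi(\xi_1)\cdots\chi(\xi_n)=1$ almost everywhere on $\Gamma$. Equivalently,
$$\chi(\xi_1+\dots+\xi_p)=\chi(\xi_1)\cdots\chi(\xi_p)\quad\text{a.e. in }\mathbb R^p. \tag{5.3}$$
Choose $\rho\in C_c^\infty$ with $\int\rho\chi\ne0$, and integrate (5.3) against $\rho(\xi_2)\cdots\rho(\xi_p)$. The left side becomes a smooth function of $\xi_1$. So $\chi$ has a smooth representative, for which (5.3) holds everywhere.

Logarithmic differentiation in $\xi_1$ shows that $\chi'/\chi$ is constant. Thus $\chi(\xi)=\epsilon e^{-iy\xi}$ with $y\in\mathbb R$, $\epsilon=\pm1$ and $\epsilon^{p-1}=1$. This means $u=\epsilon e(\cdot-y)$. Conversely, all these functions are optimizers.

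A nonzero solution $v$ of (1.2) satisfies $N(v)=\|v\|^2$ and has action $\frac{p-1}{2(p+1)}\|v\|^2$. By (1.4), $\|v\|\ge\|\phi\|$, with equality exactly when $v=\epsilon\phi(\cdot-y)$. This proves (b).

**Step 6: analyticity.** Fix $\tau$, and use the norm and the operator $R$ associated with $m_\tau$. Since $m_{\tau\pm\delta}>0$ for some $\delta>0$, the function $q/m_\tau$ is bounded. So the norms associated with $m_{\tau'}$ are uniformly equivalent for $\tau'$ near $\tau$. The equation at $\tau'$ reads
$$u+(\tau'-\tau)(q/m_\tau)(D)u-R(u^p)=0 .$$
Its derivative in $u$ at $(\tau,\phi_\tau)$ is $I-pK$, which is invertible on $X_e$. The analytic implicit function theorem gives a locally unique analytic branch of even solutions.

It remains to see that $\phi_{\tau'}$ lies on this branch. By equivalence of the norms, the sharp constants in (1.4) are bounded above and away from zero for $\tau'$ near $\tau$. So the same is true of $\|\phi_{\tau'}\|$. Proposition 9 and part (a) then give $\phi_{\tau'}\to\phi_\tau$ as $\tau'\to\tau$. Local uniqueness now proves (d). ∎

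**Remark (complex ground states).** For odd $p$, the ground states of $m(D)u=|u|^{p-1}u$ among complex functions are exactly $e^{i\alpha}\phi(\cdot-y)$. Indeed, for $u=u_1+iu_2$ we have
$$\|u\|^2=\|u_1\|^2+\|u_2\|^2,\qquad\|u\|_{L^{p+1}}^2\le\|u_1\|_{L^{p+1}}^2+\|u_2\|_{L^{p+1}}^2 .$$
So (1.4) holds with $\int|u|^{p+1}$ on the left. Equality requires $u_1,u_2$ to be multiples of translates of $\phi$, with $u_1^2$ and $u_2^2$ proportional. The translates then coincide, because Lemma 4 gives $|\phi(x)|<\phi(0)$ for $x\ne0$.

## 6. Proof of Theorem 2

We first record the standard compactness of optimizing sequences.

**Lemma 10.** *If $\|u_k\|\to\|\phi\|$ and $N(u_k)\to N(\phi)$, then the distance in $X$ from $u_k$ to the set of ground states tends to zero.*

*Proof.* It suffices to prove this along a subsequence of any given subsequence. Since $N(u_k)\le\|u_k\|_{L^\infty}^{p-1}\|u_k\|_{L^2}^2$, the norms $\|u_k\|_{L^\infty}$ stay away from zero. After translations we may assume $u_k\rightharpoonup u\ne0$.

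Put $w_k=u_k-u$. All positive powers of $w_k$ tend weakly to zero in $L^2$, so
$$N(u_k)=N(u)+N(w_k)+o(1),\qquad\|u_k\|^2=\|u\|^2+\|w_k\|^2+o(1).$$
With $\alpha=\|u\|^2/\|\phi\|^2\in(0,1]$, inequality (1.4) gives $1\le\alpha^{n/2}+(1-\alpha)^{n/2}$. Since $n>2$, this forces $\alpha=1$. So the convergence is strong, and $u$ is a ground state by Theorem 1(b). ∎

Write $\|\cdot\|_s$ for the norm associated with $m_0+s$. These norms are all equivalent.

**Part (a).** Analyticity follows from Theorem 1(d). Since $\phi_s$ is a critical point of $E+sM$, we have $d'(s)=M(\phi_s)>0$. Differentiating (1.2) gives $L\,\partial_s\phi_s=-\phi_s$, and hence the formula for $d''$. Also
$$d(s)=\tfrac{p-1}{2(p+1)}N(\phi_s)=\tfrac{p-1}{2(p+1)}\|\phi_s\|_s^2, \tag{6.1}$$
so $N(\phi_s)$ is strictly increasing in $s$. By Theorem 1(b), for every $r>0$,
$$N(u)=N(\phi_r)\quad\Longrightarrow\quad E(u)+rM(u)\ge d(r), \tag{6.2}$$
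with equality exactly when $u$ is a ground state for $m_0+r$.

Let $s$ be a strict local minimum as in the statement. Let $u_k(t)$ be continuous curves in $X$ that conserve $E$ and $M$, with $u_k(0)\to\phi_s$. For small $\eta>0$ and $r=s\pm\eta$,
$$E(u_k)+rM(u_k)\longrightarrow d(s)+(r-s)d'(s)<d(r).$$
By (6.2), for large $k$ the function $N(u_k(t))$ never takes the values $N(\phi_{s\pm\eta})$. It starts between them, so it stays between them.

Since $\eta$ is arbitrary, $N(u_k(t))\to N(\phi_s)$ uniformly in $t$. Conservation of $E+sM$ then gives $\|u_k(t)\|_s\to\|\phi_s\|_s$ uniformly in $t$. By Lemma 10, $u_k(t)$ approaches the set of ground states uniformly in $t$.

For even $p$, that set consists of the translates of $\phi_s$. For odd $p$, it also contains the translates of $-\phi_s$. These two families are a positive distance apart, because $y\mapsto\|\phi_s+\phi_s(\cdot-y)\|$ is continuous, never vanishes, and tends to $\sqrt2\|\phi_s\|$ at infinity. By continuity in $t$, the curves stay near the first family. This proves (a).

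**Growth of $d$.** Let $p\in\{2,3\}$. We claim that
$$d(s)\ge cs^{3/2}\ \text{ for large }s,\qquad d(s)\le Cs^{3/2}\ \text{ for small }s. \tag{6.3}$$

For $s\ge1$ we have $m_0+s\ge c(\xi^2+s)$. Hence $\|u\|_{L^\infty}^2\le Cs^{-1/2}\|u\|_s^2$ and $\|u\|_{L^2}^2\le s^{-1}\|u\|_s^2$. It follows that
$$\|\phi_s\|_s^2=N(\phi_s)\le Cs^{-(p+3)/4}\|\phi_s\|_s^{p+1}.$$
So $d(s)\ge cs^{(p+3)/(2p-2)}\ge cs^{3/2}$.

For small $s$ we use a wave packet with a second harmonic, as in [PS]. There is $\xi_0\ge0$ such that $m_0(\xi)\le C(\xi-\xi_0)^2$ near $\xi_0$. This follows from smoothness if $F$ attains its infimum on $(0,\infty)$. Otherwise $\inf F=F(0+)$, and it follows from convexity of $F$, with $\xi_0=0$.

Fix a nonzero real even function $a$ with $0\le\hat a\in C_c^\infty$. With $s=\varepsilon^2$, put
$$u(x)=a(\varepsilon x)\big(\cos\xi_0x+\varepsilon\cos2\xi_0x\big).$$
The symbol $m_0+s$ is $O(\varepsilon^2)$ on the Fourier support of the first term, and $O(1)$ on that of the second. Hence $\|u\|_s^2\le C\varepsilon$.

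Expand $(\cos\vartheta+\varepsilon\cos2\vartheta)^{p+1}$ in the functions $\cos j\vartheta$. All coefficients are nonnegative. The constant term is at least $3\varepsilon/4$ if $p=2$, and at least $3/8$ if $p=3$. The Fourier transform of $a^{p+1}$ is nonnegative, and we choose $a$ with $\hat a(0)>0$, so that $\int a^{p+1}>0$. Keeping only the constant term gives $N(u)\ge c\varepsilon^{2-p}$. By (1.4),
$$\|\phi_s\|_s^{p-1}\le\|u\|_s^{p+1}/N(u)\le C\varepsilon^{3(p-1)/2}.$$
This proves (6.3).

**Part (b).** By (6.3), the analytic function $g_\lambda(s)=d(s)-\lambda s$ tends to $0$ as $s\to0$, is negative for small $s$, and tends to $+\infty$ as $s\to\infty$. Its minimum is therefore negative and is attained on a compact set $Z_\lambda$. This set is finite by analyticity. For $s\in Z_\lambda$ we have $M(\phi_s)=d'(s)=\lambda$ and $E(\phi_s)=\min g_\lambda$.

Let $M(u)=\lambda$. If $N(u)\le0$, then $E(u)\ge0>\min g_\lambda$. If $N(u)>0$, then by (6.1) and (6.3) there is $r>0$ with $N(u)=N(\phi_r)$. By (6.2),
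$$E(u)\ge g_\lambda(r)\ge\min g_\lambda .$$
Equality holds exactly when $r\in Z_\lambda$ and $u$ is a ground state for $m_0+r$. Each point of the finite set $Z_\lambda$ is a strict local minimum of $g_\lambda$, so part (a) gives stability.

**Part (c).** Let $\lambda<\lambda'$, $s\in Z_\lambda$ and $s'\in Z_{\lambda'}$. Adding $g_\lambda(s)\le g_\lambda(s')$ and $g_{\lambda'}(s')\le g_{\lambda'}(s)$ gives $s\le s'$. In fact $s<s'$, since $d'(s)\ne d'(s')$. So the intervals $I_\lambda=[\min Z_\lambda,\max Z_\lambda]$ are disjoint and ordered. For $\lambda$ in a compact subset of $(0,\infty)$, they all lie in one compact subset of $(0,\infty)$.

The analytic function $d''$ is not identically zero, by (6.3). It therefore has finitely many zeros in that compact set. So, outside a locally finite set of $\lambda$, the interval $I_\lambda$ contains no zero of $d''$. For such $\lambda$, Rolle's theorem applied to $d'$ shows that $Z_\lambda$ is a single point $s$. Minimality then gives $d''(s)>0$. ∎

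## 7. Proof of Theorem 3

The equations (1.6) are the Euler–Lagrange equations of
$$\tfrac12\big((u'')^2-\omega(u')^2+u^2\big)-\tfrac{u^{p+1}}{p+1}
\quad\text{and}\quad
\tfrac12\big((z'')^2-\omega(z')^2+z^2\big)-\tfrac{(z')^{p+1}}{p+1}.$$
They are therefore Hamiltonian systems with two degrees of freedom. The eigenvalues at the origin solve $\kappa^4+\omega\kappa^2+1=0$. For $\omega<2$ the origin is hyperbolic, with two-dimensional stable and unstable manifolds.

For the first equation take $u=\phi$, with $m=\xi^4-\omega\xi^2+1$. For the second take $z=\partial_x^{-1}\phi$, with the Ostrovsky symbol. Here $z\in L^2$ because $\phi\in X$. Both functions lie in every $H^k$, so they define homoclinic orbits.

A vector tangent to both invariant manifolds along the orbit generates a solution $\zeta$ of the variational equation that decays exponentially, with its derivatives, at both ends. In the first case $\zeta\in X$ and $L\zeta=0$. In the second case $\zeta'\in X$ and $L\zeta'=0$. By Theorem 1(c), $\zeta$ is a multiple of $u'$, respectively $z'$.

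The two tangent planes thus meet in a line. They therefore span the three-dimensional tangent space of the energy level, which is transversality.

Finally, consider the first equation with $p=2$. The branch of ground states is analytic in $\omega$ by Theorem 1(d). For $\omega\le-2$ it coincides with the Amick–Toland solution, since the homoclinic solution is then unique up to translation [AT, BCT].

Let $s=2-\omega\in(0,1]$. The symbol $(\xi^2-1)^2+s\xi^2$ is comparable to $(\xi^2-1)^2+s$, uniformly in $s$, and it is at least $cs(1+\xi^2)$. Comparing the sharp constants in (1.4) and using (6.3), we get $\|\phi\|^2\le Cs^{3/2}$. Hence $\|\phi\|_{H^1}^2\le Cs^{1/2}$, which tends to zero as $\omega\uparrow2$. ∎

**Remark.** For $|\omega|<2$ the origin is a saddle-focus. Devaney [De] proved that a transverse homoclinic orbit to a saddle-focus of an analytic Hamiltonian system with two degrees of freedom forces a Smale horseshoe in its energy level. Both equations (1.6) therefore have horseshoes for every $\omega\in(-2,2)$ and every integer $p\ge2$.
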